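# The dry Ten Martini problem for the extended Harper model and for graphene

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every irrational frequency and all nonnegative couplings, we determine exactly which spectral gaps of the extended Harper model are open. In particular, for nonzero coupling the spectrum is always a Cantor set. We also solve the same problem for the honeycomb lattice in a magnetic field. On the isotropic triangular and honeycomb lattices, exactly one of the four parity classes of gaps is closed, at every irrational flux. The main tool is a monotonicity law: within a parity class, the maximum of the Lyapunov exponent in a gap decreases with the gap label.

## 1. Results

Fix an irrational $\alpha\in\mathbb R$ and put $\omega=2\pi\alpha$. For $\lambda=(\lambda_1,\lambda_2,\lambda_3)\in[0,\infty)^3$, Thouless's extended Harper model [Th] is
$$(H_xu)_n=c(x+(n+\tfrac12)\omega)u_{n+1}+\overline{c(x+(n-\tfrac12)\omega)}\,u_{n-1}+2\cos(x+n\omega)u_n,$$
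where $c(y)=\lambda_1e^{-iy}+\lambda_2+\lambda_3e^{iy}$. The case $\lambda_1=\lambda_3=0$ is the almost Mathieu operator (AMO), and $\lambda=(1,1,0)$ is the isotropic triangular lattice.

Let $\Sigma$ be the spectrum and $N$ the integrated density of states. On each component of $\mathbb R\setminus\Sigma$,
$$1-N=m\alpha+k,\qquad m,k\in\mathbb Z .$$
A label $m\alpha+k\in[0,1]$ is determined by $j=|m|$ and $\varepsilon=(-1)^k$, and every pair $(j,\varepsilon)$ occurs. Let $G_{j,\varepsilon}$ be the set of $E\notin\Sigma$ with this label. The gap is *open* if this set is nonempty, and *closed* otherwise. The sets $G_{0,\pm}$ are the two unbounded components. The *class* of $G_{j,\varepsilon}$ is $(j\bmod 2,\varepsilon)$. The dry Ten Martini problem asks whether all gaps are open.

### Previous results

For the AMO, Cantor spectrum is due to Avila and Jitomirskaya [AJ], following Puig [Pu] and others. Avila, You and Zhou [AYZ] proved that all gaps are open at noncritical coupling. Borgnia and Faust [BF] settled the critical case in 2026, and [GJY] reports another proof by Avila, You and Zhou. For extensions to Type I Schrödinger operators see [Ge, LXZ]. Ge, You and Zhou [GYZ] found the exact decay rate of the noncritical AMO gaps under an arithmetic condition on $\alpha$.

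For the extended Harper model, put $\beta(\alpha)=\limsup_n\frac1n\log(1/\|n\alpha\|)$.

- Han [Ha] studied gap opening when $\beta(\alpha)=0$ and $\lambda$ is non-self-dual, meaning that $1$ or $\lambda_2$ is strictly the largest of $1,\lambda_2,\lambda_1+\lambda_3$.
- Shi and Yuan [SY] proved exponential upper bounds on the gaps in that regime when $\beta(\alpha)$ is small relative to the Lyapunov exponent. Their result does not decide whether a gap is open.
- By Avila, Jitomirskaya and Marx [AJM], the spectrum has measure zero, and so is a Cantor set, on the critical hypersurfaces.

To my knowledge, gap opening was unknown for general Liouville frequencies, on the critical hypersurfaces away from the AMO, and in the self-dual region. In the anisotropic self-dual region I know of no proof even of Cantor spectrum for all frequencies. For graphene, Becker, Han and Jitomirskaya [BHJ] proved Cantor spectrum.

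### New results

Let $t_1\ge t_2\ge t_3$ be the numbers $1,\lambda_2,\lambda_1+\lambda_3$ in decreasing order, and let $P=\lambda_1\lambda_3$. For $j\ge1$ put
$$b_{j,\varepsilon}=t_2^2+t_3^2+2\varepsilon t_2t_3\cos\big(\pi(j-1)\alpha\big)-4P\sin^2\big(\pi(j-1)\alpha\big).$$

**Theorem 1.** *For every irrational $\alpha$, every $\lambda\in[0,\infty)^3$ and every $j\ge1$,*
$$G_{j,\varepsilon}\text{ is open}\iff \prod_{1\le i\le j,\ i\equiv j\ (2)}b_{i,\varepsilon}\neq0 .$$

**Corollary 2.** *Let $\lambda\ne0$.*

1. *$\Sigma$ is a Cantor set for every irrational $\alpha$.*
2. *Suppose $t_2^2>4P$. If $t_2\ne t_3$, all gaps are open. If $t_2=t_3$, as on the isotropic triangular lattice, the closed gaps are exactly those with $m$ and $k$ both odd. When $t_2^2\le4P$, the same conclusions hold for all but countably many $\alpha$.*
3. *If $t_2^2\ge4P$, then $\sum_{j\text{ odd}}|G_{j,\varepsilon}|=2(t_2+\varepsilon t_3)$ and $|\Sigma|=4(t_1-t_2)$.*

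Theorem 1 is an analogue of Ince's coexistence theorem for periodic equations [MW]. It also shows that [Ha, Theorem 1.1], which asserts that all gaps are open throughout the non-self-dual regime, must exclude certain parameters. For example, if $\lambda_1+\lambda_3=1<\lambda_2$, the dual operator at one symmetric phase splits into two mirror-image half-lines. Its eigenvalues are then double, so Puig's simplicity argument does not apply.

The honeycomb lattice with flux $\omega$ per hexagon and hoppings $\tau_1\ge\tau_2\ge\tau_3>0$ is described by
$$H^{\rm hex}_x=\begin{pmatrix}0&D_x\\ D_x^*&0\end{pmatrix},\qquad (D_xu)_n=(\tau_1+\tau_3e^{i(x+n\omega)})u_n+\tau_2u_{n+1}.$$
Graphene is the case $\tau_1=\tau_2=\tau_3$. Let $\nu=2N^{\rm hex}-1$ be the filling per cell, measured from zero energy.

**Theorem 3.** *Let $\alpha$ be irrational. The gap of $H^{\rm hex}$ with label $\nu=m\alpha+k\in(-1,1)$, $m\neq0$, is closed if and only if $\tau_1=\tau_2$ and $m,k$ are both even.*

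Return to $H_x$. Its Lyapunov exponent is constant on $\Sigma$ [JM]. Let $L$ be the exponent minus this constant. Define the *height* $h_{j,\varepsilon}=\sup_{G_{j,\varepsilon}}L$, with $h_{j,\varepsilon}=0$ for a closed gap.

**Theorem 4.** *Let $\alpha$ be irrational.*

1. *For all $\lambda$, $j$ and $\varepsilon$, $\ h_{j+2,\varepsilon}\le h_{j,\varepsilon}$.*
2. *For the AMO $u_{n+1}+u_{n-1}+2\lambda\cos(x+n\omega)u_n$ with scalar coupling $\lambda>0$, the heights $h_j=h_{j,\pm}$ satisfy*
$$h_1>h_2>h_3>\cdots>0,\qquad \liminf_{j\to\infty}\tfrac1j\log h_j\ge-8|\log\lambda| .$$

Thus at critical coupling the heights decay subexponentially, with no arithmetic assumption. The constant $8$ is not expected to be sharp.

Gap heights were used by Riedel and by Borgnia and Faust, who proved monotonicity in the *coupling* (see [BF]). Here we fix the coupling and compare different *labels*. A spectral flow argument shows that the open gaps of each class form an initial segment (§§3–4). A trace formula then counts them (§5). We use neither localization nor almost reducibility, and we do not use the known results on the AMO.

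## 2. Preliminaries

Write $\langle\cdot\rangle$ for the mean over a period, and $\hat v_n$ for the coefficient of $e^{inx}$ in $v$. For real trigonometric polynomials $v$ and $w\ge0$, $w\not\equiv0$, let $J[v,w]$ be the family
$$(J_xu)_n=a_nu_{n+1}+a_{n-1}u_{n-1}+v(x+n\omega)u_n,\qquad a_n=\sqrt{w(x+(n+\tfrac12)\omega)} .$$
Its transfer matrix, acting on $(u_0,u_{-1}/a_{-1})$ up to a positive factor, is
$$A_E(x)=\begin{pmatrix}E-v(x)&-W(x)\\1&0\end{pmatrix},\qquad W(x)=w(x-\omega/2).$$
Put
$$L(E)=\int\log|E-t|\,dN(t)-\tfrac12\langle\log w\rangle .$$
We define gaps and heights as in §1, and use the following known facts.

**(F1)** [Te, JM] The spectrum $\Sigma$ is independent of $x$ and equals $\operatorname{supp}dN$. The function $N$ is continuous, so $\Sigma$ has no isolated points. The top Lyapunov exponent of $A_E$ is $L(E)+\frac12\langle\log w\rangle$, and $L\ge0$. By its definition, $L$ is strictly concave on bounded gaps and strictly monotone on $G_{0,\pm}$. In particular $L>0$ off $\Sigma$.

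**(F2)** (Johnson's theorem; see [Ma].) If $w>0$, then $E\notin\Sigma$ if and only if $A_E/\sqrt W$ is uniformly hyperbolic. The stable and unstable lines are then analytic in $x$.

In that case let $U(x)$, $x\in\mathbb R$, be a continuous unit vector in the stable line. Suppose its angle $\vartheta$ satisfies $\vartheta(x+2\pi)=\vartheta(x)+m\pi$. The standard lift of $A_E(x)$ sends $\vartheta(x)$ to $\vartheta(x+\omega)+k\pi$ for some integer $k$. The mean rotation per step is therefore $\pi(m\alpha+k)$, and by oscillation theory it equals $\pi(1-N(E))$. So on $G_{j,\varepsilon}$ the stable line turns through $\pm j\pi$ per period, and
$$U(x+2\pi)=(-1)^jU(x),\qquad A_E(x)U(x)=\kappa(x)U(x+\omega),\quad \operatorname{sign}\kappa=\varepsilon. \tag{1}$$

**(F3)** [AJS] At irrational frequency, the top Lyapunov exponent is continuous on analytic matrix cocycles, invertible or not.

**(F4)** [Av] Suppose an analytic $SL(2,\mathbb R)$ cocycle with irrational frequency has positive exponent and is not uniformly hyperbolic. Then its exponent on the line $\operatorname{Im}x=\eta$ has right derivative at least $1$ at $\eta=0$.

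We treat zeros of $w$ by replacing $w$ with $w+\delta$, which changes $J_x$ continuously in norm. A point $E\notin\Sigma$ stays off the spectrum for small $\delta$. It also keeps its label, because $N_\delta(E)$ is continuous in $\delta$ and lies in a countable set for $\delta>0$.

Call $(v,w)$ *admissible* if $\deg v\le1$, $\deg w\le2$, and both roots of $z^2+\hat v_{-1}z+\hat w_{-2}$ satisfy $\log|z|\le\frac12\langle\log w\rangle$. Then $(v,w+\delta)$ is admissible too. The next lemma follows the method of [JM].

**Lemma 5.** *If $(v,w)$ is admissible, then $L=0$ on $\Sigma$. For $j\geq1$, the height $h_{j,\varepsilon}$ of $J[v,w+\delta]$ tends to that of $J[v,w]$ as $\delta\downarrow0$.*

*Proof.* Suppose first that $w>0$. Let $\ell(\eta)$ be the top exponent of $A_E(\cdot+i\eta)$, which is convex in $\eta$. Put $q=e^{i\omega}$ and $\zeta=e^{-ix}$. Conjugating the cocycle by $\operatorname{diag}(\zeta,1)$ gives
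$$\zeta\left[\begin{pmatrix}-q\hat v_{-1}&-q^2\hat w_{-2}\\1&0\end{pmatrix}+o(1)\right]\qquad(\operatorname{Im}x\to+\infty).$$
By admissibility, $\ell(\eta)\le\eta+\frac12\langle\log w\rangle+o(1)$.

The mean of $\log|W(\cdot+i\eta)|$ is constant for small $\eta$. So if $E\in\Sigma$ and $L(E)>0$, then (F4) and convexity give $\ell(\eta)\ge\eta+L(E)+\frac12\langle\log w\rangle$ for all $\eta\ge0$. This is a contradiction. If $w$ has zeros, let $\delta\downarrow0$ and use (F3) and continuity of the spectrum.

Persistence of labels and (F3) show that the heights are lower semicontinuous in $\delta$. Conversely, suppose $E_\delta$ lies in the gap $(j,\varepsilon)$ of $J[v,w+\delta]$, with $L_\delta(E_\delta)\ge\sigma>0$. Any limit point $E$ has $L(E)\ge\sigma$. Hence $E\notin\Sigma$, and $E$ has the same label. ∎

## 3. Many energies have conjugate cocycles

**Proposition 6.** *Let $\mu\in\{1,\frac12\}$, $\deg v\le1$, $\deg w\le2\mu$ and $w>0$. Put $v^\sharp(x)=v(x+(1-\mu)\omega)$, and mark objects belonging to $J[v^\sharp,w]$ by $\sharp$. If $E\in G_{j,\varepsilon}$ with $j\geq1$, then the equation $L^\sharp(E')=L(E)$ has at least $j$ distinct solutions in*
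$$\bigcup_{i\equiv j+2\mu\ (2)}G^\sharp_{i,\varepsilon}.$$

*Proof.* Let $\Pi(x)$ be the real traceless involution equal to $+1$ on the unstable line of $A_E$ and to $-1$ on the stable line. Multiplication by $\Pi$ commutes with
$$(TF)(x)=A_E(x-\omega)F(x-\omega).$$

We work in the $L^2$ space of $\mathbb C^2$-valued functions with $F(x+2\pi)=(-1)^{2\mu}F(x)$. Let $\mathcal H$ consist of those $F$ for which $F_1$ has only frequencies $\ge1-\mu$ and $F_2$ has only frequencies $\ge\mu$. Put $\mathcal H_d=e^{-idx}\mathcal H$. The *leading vector* of $F\in\mathcal H_d$ is the pair of coefficients at the lowest allowed frequencies. We need three elementary properties.

(a) $T$ maps $\mathcal H_d$ to $\mathcal H_{d+1}$ and acts on leading vectors by $e^{id\omega}\Lambda$, where
$$\Lambda=\begin{pmatrix}-e^{i\mu\omega}\hat v_{-1}&-e^{i\mu\omega}\hat W_{-2\mu}\\ 2\mu-1&0\end{pmatrix}.$$

(b) If $F\in\mathcal H_d$ and $F'\in\mathcal H_{d'}$, then $\det(F,F')$ has only frequencies $\ge1-d-d'$. Its coefficient at $1-d-d'$ is the determinant of the leading vectors.

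(c) No nonzero real $f\in\mathcal H$ satisfies $\Pi f=f$ or $\Pi f=-f$. Indeed, a real element of $\mathcal H$ is zero if $\mu=\frac12$, and is a constant multiple of $(1,0)$ if $\mu=1$. The line through $(1,0)$ is not invariant under $A_E$.

For $\theta\in[0,\pi]$ define the real vector space
$$V_\theta=\{f\text{ real}: e^{-i\theta\Pi/2}f\in\mathcal H\}.$$

**Step 1: $V_\theta$ is a Toeplitz kernel.** Let $\Omega=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$. Then $\mathcal H^\perp=\Omega\overline{\mathcal H}$, where the bar denotes complex conjugation. The matrix $S=-\Omega\Pi$ is real symmetric with determinant $-1$. Hence
$$\Psi_\theta=i\Omega e^{i\theta\Pi}=i\Omega\cos\theta+S\sin\theta$$
is Hermitian and invertible. The Toeplitz operators $\mathcal T_\theta=\operatorname{pr}_{\mathcal H}\Psi_\theta|_{\mathcal H}$ therefore form a norm-continuous path of self-adjoint Fredholm operators, with $\mathcal T_\pi=-\mathcal T_0$.

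Put $f=e^{i\theta\Pi/2}F$. Then $F\in\ker\mathcal T_\theta$ exactly when both $e^{-i\theta\Pi/2}f$ and $e^{-i\theta\Pi/2}\bar f$ lie in $\mathcal H$. Thus $\ker\mathcal T_\theta\cong V_\theta\otimes\mathbb C$.

Kernel elements are smooth. Indeed $F=\operatorname{pr}_{\mathcal H}\Psi_\theta^{-1}(\Psi_\theta F)$ with $\Psi_\theta F\in\mathcal H^\perp$, and Hankel operators with smooth symbols are smoothing.

**Step 2: a nonzero $f\in V_\theta$ gives a conjugacy.** Let $F=e^{-i\theta\Pi/2}f$. Since $\det e^{-i\theta\Pi/2}=1$,
$$\det(T^nf,f)=\det(T^nF,F).$$
The left side is real, and the right side has only frequencies $\ge1-n$. So $\det(Tf,f)$ is a constant $c_0$, and $\det(T^2f,f)$ is a real trigonometric polynomial of degree at most one.

Suppose $c_0=0$. A nonzero Hardy function is nonzero almost everywhere, so $f$ spans a measurable invariant line field. Wherever this line is not stable, its angle with the unstable line tends to zero along the forward orbit. By recurrence and ergodicity, the field is almost everywhere stable or almost everywhere unstable. Then $\Pi f=\pm f$ and $f=e^{\pm i\theta/2}F\in\mathcal H$, contradicting (c). Thus $c_0\ne0$.

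Since $\det(T^2f,Tf)=W(x-\omega)c_0$, we obtain
$$T^2f=p\,Tf-W(x-\omega)f,\qquad p=c_0^{-1}\det(T^2f,f).$$
Let $\ell$ be the leading vector of $F$. By (a), (b) and the Cayley–Hamilton theorem,
$$\hat p_{-1}=\frac{e^{i\omega}\det(\Lambda^2\ell,\ell)}{\det(\Lambda\ell,\ell)}=e^{i\omega}\operatorname{tr}\Lambda=-e^{i(1+\mu)\omega}\hat v_{-1}.$$
Therefore $p(x)=E'-v^\sharp(x-2\omega)$ for some real $E'$.

Put $\tilde f=Tf-(E'-v^\sharp(x-\omega))f$. Then $T\tilde f=-W(x-\omega)f$. So the real matrix $B=(f,\tilde f)$ has constant nonzero determinant and satisfies
$$A_E(x)B(x)=B(x+\omega)A^\sharp_{E'}(x),\qquad B(x+2\pi)=(-1)^{2\mu}B(x).$$
It follows that $L^\sharp(E')=L(E)$. By (F2) and (1), $E'$ lies in a gap of the stated class.

Moreover $\dim V_\theta\le1$. For any $f'\in V_\theta$, property (b) shows that $\det(f,f')=0$ and that $\det(Tf,f')$ is constant. So $f'$ is a constant multiple of $f$.

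**Step 3: different $\theta\in[0,\pi)$ give different $E'$.** Suppose nonzero $f\in V_\theta$ and $f'\in V_{\theta'}$ give the same $E'$, where $\theta\neq\theta'$. Let $B,B'$ be the corresponding matrices. Then $B'B^{-1}$ is a continuous periodic self-conjugacy of $A_E$. It preserves the stable and unstable lines and acts on them by invariant, hence constant, real scalars $c_\pm\ne0$.

Decompose $F=F_++F_-$ with $\Pi F_\pm=\pm F_\pm$. Since $f'=B'B^{-1}f$,
$$e^{-i\theta'\Pi/2}f'=c_+e^{-i(\theta'-\theta)/2}F_++c_-e^{i(\theta'-\theta)/2}F_-\in\mathcal H .$$
The ratio of the two coefficients is not real, because $0<|\theta-\theta'|<\pi$. As $F_++F_-\in\mathcal H$ too, both $F_\pm$ lie in $\mathcal H$. The functions $e^{\pm i\theta/2}F_\pm$ are real, so they vanish by (c). This contradicts $f\ne0$.

**Step 4: $V_\theta\neq0$ for at least $j$ values $\theta\in[0,\pi)$.** We use spectral flow, the net number of eigenvalues passing from $(-\infty,0)$ to $[0,\infty)$. It is additive and invariant under homotopies with fixed endpoints, which need not be invertible [Ph].

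The symbol $i\Omega\cos\theta+S\sin\theta$ stays invertible when $S$ is deformed through real symmetric matrices of negative determinant. Such a deformation fixes $\mathcal T_0$ and $\mathcal T_\pi$. By first removing its trace, we can deform $S$ to
$$\begin{pmatrix}\cos nx&\sin nx\\ \sin nx&-\cos nx\end{pmatrix}$$
for some integer $n$. The null lines of this quadratic form turn through $n\pi$ per period. The stable line is a null line of $S$, so $|n|=j$.

In an eigenbasis of $i\Omega$, the deformed symbol is
$$\begin{pmatrix}\cos\theta&e^{\pm ijx}\sin\theta\\ e^{\mp ijx}\sin\theta&-\cos\theta\end{pmatrix}.$$
Its Toeplitz operator on the Hardy space $H^2(\mathbb C^2)$ is the direct sum of an involution and the scalar $\pm\cos\theta$ on a $j$-dimensional space. Its spectral flow on $[0,\pi]$ thus has modulus $j$.

If $\mu=\frac12$, then $\mathcal H=e^{ix/2}H^2(\mathbb C^2)$, so $\mathcal T_\theta$ has this spectral flow.

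If $\mu=1$, then $H^2(\mathbb C^2)=\mathcal H\oplus\mathbb C(0,1)$. Join $\mathcal T_\theta\oplus1$ linearly to the Toeplitz operator on $H^2(\mathbb C^2)$, from which it differs by finite rank. At $\theta=0$ and $\theta=\pi$ this changes only the action on constant vectors, from $\operatorname{diag}(0,1)$ to $\pm i\Omega$. Both side paths have spectral flow $-1$, so they cancel. Again the spectral flow of $\mathcal T_\theta$ has modulus $j$.

We may assume that only finitely many $\mathcal T_\theta$ have a kernel. The kernels are one-dimensional, so each interior $\theta$ with a kernel contributes at most $1$ in modulus. If $\mathcal T_0=-\mathcal T_\pi$ has a kernel, the initial point contributes $0$ or $-1$ and the final point contributes $0$ or $+1$. Together they contribute at most $1$ in modulus. This proves Step 4, and Steps 2–4 give the proposition. ∎

## 4. Monotonicity of the heights

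**Proposition 7.** *Let $(v,w)$ be admissible.*

1. *For $j\ge2$, $\ h_{j,\varepsilon}\le h_{j-2,\varepsilon}$.*
2. *If $\deg w\le1$ and $v^\sharp=v(\cdot+\omega/2)$, then $h_{j,\varepsilon}\le h^\sharp_{j-1,\varepsilon}$ for $j\ge1$.*

*Both inequalities are strict if $w>0$ and $h_{j,\varepsilon}>0$.*

*Proof.* In part 2 the pair $(v^\sharp,w)$ is also admissible, since $\hat w_{-2}=0$. By Lemma 5 we may assume $w>0$ and $\sigma:=h_{j,\varepsilon}>0$.

The function $L$ is continuous and vanishes on $\Sigma$, so only finitely many gaps have height $\ge\sigma$. A bounded gap contains two, one or no solutions of $L=\sigma$, according as its height is greater than, equal to or less than $\sigma$. An unbounded gap contains one solution. For either parity of $n$, the gaps $G_{n,\varepsilon},G_{n-2,\varepsilon},\dots$ therefore contain at most $n+1$ solutions.

For part 1, let $n\ge j$ be the largest index in the class with $h_{n,\varepsilon}\ge\sigma$. Apply Proposition 6 with $\mu=1$ at a point of $G_{n,\varepsilon}$ where $L=\sigma$. It gives at least $n$ solutions in the class. The gap $G_{j,\varepsilon}$ contains only one. If also $h_{j-2,\varepsilon}\le\sigma$, there would be at most $n-1$ solutions, a contradiction.

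For part 2, the case $j=1$ is trivial. Suppose $j\geq2$ and $h^\sharp_{j-1,\varepsilon}\le\sigma$. By part 1, all later gaps of that class have height less than $\sigma$. So that class contains at most $j-1$ solutions of $L^\sharp=\sigma$. Proposition 6 with $\mu=\frac12$ gives at least $j$, a contradiction. ∎

## 5. Counting the open gaps

Comparing even and odd states at symmetric phases goes back, for rational $\alpha$, to Thouless [Th] and to Avron, van Mouche and Simon [AMS]. We use all moments of this comparison, directly at irrational $\alpha$.

### 5.1 Symmetry in the couplings

Consider the algebra with basis $Z_{p,l}$, $(p,l)\in\mathbb Z^2$, and product
$$Z_{p,l}Z_{p',l'}=e^{i\omega(p'l-pl')/2}Z_{p+p',l+l'}.$$
It has representations $(\pi_x(Z_{p,l})u)_n=e^{ip(x+(n+l/2)\omega)}u_{n+l}$.

Given real $s_1,s_2,s_3$, choose $r,r'\in\mathbb C$ with $r+r'=s_3$ and $rr'=P$. Put
$$\begin{aligned}K(s_1;s_2,s_3)={}&s_1(Z_{1,0}+Z_{-1,0})+s_2(Z_{0,1}+Z_{0,-1})\\&+r(Z_{1,1}+Z_{-1,-1})+r'(Z_{1,-1}+Z_{-1,1}).\end{aligned}$$
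The matrix $\pi_x(K)$ is tridiagonal, though not necessarily self-adjoint. Its diagonal entries are $v_n=2s_1\cos(x+n\omega)$. The product of its $(n,n+1)$ and $(n+1,n)$ entries is $w_n=w_{s_2,s_3}(x+(n+\frac12)\omega)$, where
$$w_{s_2,s_3}(y)=s_2^2+s_3^2+2s_2s_3\cos y-4P\sin^2y=(s_3+s_2\cos y)^2+(s_2^2-4P)\sin^2y. \tag{2}$$

The coefficient of $Z_{0,0}$ in $K^n$ is $\langle\pi_x(K^n)_{00}\rangle$. It depends only on the diagonal entries and these products, so it is symmetric in $s_2,s_3$. The anti-automorphism $\iota:Z_{p,l}\mapsto Z_{l,p}$ exchanges $s_1$ and $s_2$. Hence this coefficient is symmetric in all three parameters. The map $\iota$ is Aubry duality, and the first symmetry is the gauge transformation used in [BJK].

Since $H_x=\pi_x(K(1;\lambda_2,\lambda_1+\lambda_3))$, the family $H$ has the same density of states, and hence the same spectrum and gaps, as
$$J=J[2t_2\cos,\,w],\qquad w=w_{t_1,t_3}.$$
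Here $w\ge0$ because $t_1\ge\lambda_1+\lambda_3\ge2\sqrt P$.

This pair is admissible. With $r_1=\frac12(t_1+\sqrt{t_1^2-4P})$ we have $w=|r_1e^{iy}+t_3+(P/r_1)e^{-iy}|^2$. Jensen's formula gives $\frac12\langle\log w\rangle\ge\log r_1$, and the roots of $z^2+t_2z+P$ have modulus at most $r_1$.

By Lemma 5 and the Thouless formula, the function $L$ of $J$ is the function $L$ of §1. Proposition 7 now proves **Theorem 4(1)**.

### 5.2 Reflection determinants

For $e\in\{0,1\}$ and $\varepsilon=\pm1$, let $x_{e,\varepsilon}=\pi(1-\varepsilon)/2-e\omega/2$. At this phase $\pi_x(K)$ commutes with the reflection $n\mapsto e-n$. Define
$$\varphi_{e,\varepsilon}(X)=\sum_n\pi_{x_{e,\varepsilon}}(X)_{n,e-n}.$$
Then $\varphi_{e,\varepsilon}(Z_{p,l})$ equals $\varepsilon^p$ if $l\equiv e\pmod2$, and is zero otherwise. Checking on the basis gives
$$\varphi_{e,\varepsilon}\circ\iota=\tfrac12\sum_{e',\varepsilon'}(\varepsilon')^{e}\varepsilon^{e'}\varphi_{e',\varepsilon'}. \tag{3}$$

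For large $z$, put
$$\Delta_{e,\varepsilon}(z)=z^{1-e}\exp\Big(-\sum_{n\ge1}\frac{\varphi_{e,\varepsilon}(K^n)}{nz^n}\Big).$$
On a sufficiently large symmetric box, $\varphi_{e,\varepsilon}(K^n)$ is the trace on even vectors minus the trace on odd vectors. So $\Delta_{e,\varepsilon}$ is the coefficientwise limit of $\det(z-K_{\rm even})/\det(z-K_{\rm odd})$. Expanding the determinants gives
$$\Delta_{0,\varepsilon}=z-v_0-2w_0M,\qquad \Delta_{1,\varepsilon}=\frac{1-\gamma M}{1+\gamma M},\qquad M=\cfrac1{z-v_1-\cfrac{w_1}{z-v_2-\cdots}}. \tag{4}$$
Here $v_n,w_n$ are taken at the phase $x_{e,\varepsilon}$, and $\gamma=s_2+\varepsilon s_3$ is the central hopping.

From now on, $\Delta_{e,\varepsilon}$ refers to $K(t_2;t_1,t_3)$ and $\widetilde\Delta_{e,\varepsilon}$ refers to its dual $K(t_1;t_2,t_3)$. For the dual,
$$w_n=b_{2n+2-e,\varepsilon}\quad(n\geq0),\qquad \gamma^2=b_{1,\varepsilon}. \tag{5}$$

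Since $t_1+\varepsilon t_3\geq0$, the $\Delta_{e,\varepsilon}$ are also given by (4) for the self-adjoint family $J$. In terms of its even and odd parts,
$$\Delta_{0,\varepsilon}=z-v_0-2w_0\,(z-J_{\rm odd})^{-1}_{11},\qquad 1/\Delta_{0,\varepsilon}=(z-J)^{-1}_{00},$$
$$\Delta_{1,\varepsilon}=1-2\gamma\,(z-J_{\rm odd})^{-1}_{11},\qquad 1/\Delta_{1,\varepsilon}=1+2\gamma\,(z-J_{\rm even})^{-1}_{11}.$$
So each $\Delta_{e,\varepsilon}$ is analytic and nonzero off $\Sigma$, is real on gaps, and has nonnegative imaginary part in the upper half-plane. Let $I=[E_-,E_+]$ be the convex hull of $\Sigma$. The exponential Herglotz representation gives
$$\Delta_{e,\varepsilon}(z)=(z-E_-)^{1-e}\exp\int_I\frac{\xi_{e,\varepsilon}(t)}{t-z}\,dt,\qquad \xi_{e,\varepsilon}(t)=\tfrac1\pi\arg\Delta_{e,\varepsilon}(t+i0)\in[0,1]. \tag{6}$$

**Lemma 8.** *Almost everywhere on $\Sigma$, all four functions $\xi_{e',\varepsilon'}$ equal $\frac12$. On an open gap $G=G_{j,\varepsilon}$ there is a sign $s_G$ such that, for all $e',\varepsilon'$,*
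$$\xi_{e',\varepsilon'}=\tfrac12+\tfrac12s_G(\varepsilon')^{j}\varepsilon^{e'} .$$

*Proof.* If $w$ has a zero, then (2) gives $t_1=t_2=t_3$ or $t_1^2=4P$. The second case means $\lambda_1=\lambda_3$ and $\lambda_1+\lambda_3\ge\max(1,\lambda_2)$. In both cases $|\Sigma|=0$ by [AJM]; see the introduction of [BJK] for this statement.

Suppose $w>0$. Since $L=0$ on $\Sigma$, Kotani's theorem [Te] says that $\Sigma$ is an essential support of the half-line absolutely continuous spectrum for almost every phase. By Remling's theorem [Re], all right limits are reflectionless on that support. Every $J_x$ is such a right limit. Thus, for every $x$, the Weyl functions $M$ of $[1,\infty)$ and $M_-$ of $(-\infty,0]$ satisfy
$$w_0\,M(t+i0)\,\overline{M_-(t+i0)}=1\quad\text{for a.e. }t\in\Sigma .$$
For $e'=1$ we have $M_-=M$, so $|\gamma M|=1$. For $e'=0$ we have $1/M_-=z-v_0-w_0M$, so $\Delta_{0,\varepsilon'}=w_0(\overline M-M)$. In both cases the boundary value of $\Delta_{e',\varepsilon'}$ is purely imaginary. It is nonzero almost everywhere, which proves the first claim.

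The second claim concerns only the signs of the four nonzero numbers $\Delta_{e',\varepsilon'}(E)$ for $E\in G$. They depend continuously on $\delta$ under $w\to w+\delta$, so we may assume $w>0$. We use only that $v$ and $w$ are even.

By (1), the solution $u(x)$ decaying at $+\infty$ can be chosen continuously in $x\in\mathbb R$, with
$$u_n(x+2\pi)=(-1)^ju_n(x),\qquad u_{n+1}(x)=\tilde\kappa(x)u_n(x+\omega),\quad\operatorname{sign}\tilde\kappa=\varepsilon .$$
The sequence $\tilde u_n(x)=u_{-n}(-x)$ solves the same equation and decays at $-\infty$. Hence $u_0\tilde u_1-u_1\tilde u_0$ never vanishes, and its sign does not depend on $x$.

At $x=x_{e',\varepsilon'}$, the sequence $\tilde u_n$ is a positive multiple of $(\varepsilon')^j\varepsilon^{e'}u_{e'-n}$. The constant sign is therefore $(\varepsilon')^j\varepsilon^{e'}$ times the sign of
$$u_0(u_{-1}-u_1)\quad(e'=0),\qquad u_0^2-u_1^2\quad(e'=1).$$
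Since $M=u_1/(a_0u_0)$, formula (4) gives
$$\Delta_{0,\varepsilon'}=a_0\frac{u_{-1}-u_1}{u_0},\qquad \Delta_{1,\varepsilon'}=\frac{u_0-u_1}{u_0+u_1}.$$
So the four numbers $(\varepsilon')^j\varepsilon^{e'}\Delta_{e',\varepsilon'}(E)$ have the same sign. ∎

The four sign patterns in Lemma 8 are the rows of the matrix in (3), and these rows are orthogonal. Combining (3), (6) and Lemma 8 therefore separates the four classes:
$$\widetilde\Delta_{e,\varepsilon}(z)=(z-E_-)^{1-e}\exp\int_I\frac{\tilde\xi_{e,\varepsilon}(t)}{t-z}\,dt,\qquad \tilde\xi_{e,\varepsilon}=\mathbf 1_{\{(e,\varepsilon)=(0,+)\}}+\sum_{G}s_G\mathbf 1_G. \tag{7}$$
The sum runs over the bounded open gaps of class $(e,\varepsilon)$ only.

### 5.3 The count

**Proposition 9.** *The number $n\in\{0,1,\dots,\infty\}$ of bounded open gaps of class $(e,\varepsilon)$ equals the number $n_*$ of initial nonzero terms of the sequence $b_{2-e,\varepsilon},b_{4-e,\varepsilon},\dots$.*

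*Proof.* We show that each number is finite exactly when $\widetilde\Delta_{e,\varepsilon}$ is rational, and that it then equals the number of finite poles, counted with multiplicity.

The tails of the continued fraction in (4) satisfy $M_i=1/(z-v_i-w_iM_{i+1})$ and $M_i\sim1/z$. If $w_i=0$, then $M_i$ has degree one. If $w_i\ne0$, then $M_i$ is rational of degree $d$ exactly when $M_{i+1}$ is rational of degree $d-1$. So $M$ is rational exactly when some $w_i$ with $i\ge1$ vanishes, and its degree is the first such $i$. By (4) and (5), this proves the assertion for $n_*$.

If $n<\infty$, then (7) is a rational function with exactly $n$ finite poles. There is no cancellation, since $\Sigma$ has no isolated points.

Finally, suppose $\widetilde\Delta_{e,\varepsilon}$ is rational and $n=\infty$. Then $\tilde\xi_{e,\varepsilon}$ is almost everywhere a step function with finitely many steps. So it is constant on an open interval $I'$ containing two gaps of the class, and $I'$ meets $\Sigma$.

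By (7), almost every point of $I'$ lies in a gap of this class, always with the same sign $s_G$. By Lemma 8, each of $\xi_{0,\pm}$ is almost everywhere constant on $I'$, with value $0$ or $1$. By (6), both functions $1/\Delta_{0,\pm}$ continue analytically through $I'$ with real values. Hence the spectral measures of $\delta_0$ for $J_0$ and $J_\pi$ vanish on $I'$.

By (2), a zero of $w$ must have $\cos y=-t_3/t_1$. The sets $\{\cos((2i+1)\pi\alpha)\}_i$ and $\{-\cos((2i+1)\pi\alpha)\}_i$ are disjoint. So at least one of $J_0,J_\pi$ has no vanishing hopping, and $\delta_0$ is cyclic for its even part. The even and odd parts have the same essential spectrum, which must be $\Sigma$. The spectral measure of $\delta_0$ therefore has support $\Sigma$, a contradiction. ∎

## 6. Proofs of Theorem 1, Corollary 2 and Theorem 3

**Proof of Theorem 1.** A gap is open exactly when its height is positive. By Theorem 4(1), the bounded open gaps of each class form an initial segment. Proposition 9 gives its length. ∎

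**Proof of Corollary 2.** Since $\lambda\ne0$, we have $t_2>0$. So $w_{t_2,t_3}$ is a nonzero polynomial of degree at most two in $\cos y$. The numbers $b_{j,\varepsilon}$ are its values at the distinct points $\varepsilon\cos(\pi(j-1)\alpha)$, so at most two of them vanish. Hence at least two classes consist entirely of open gaps. The labels of a class are dense in $[0,1]$, and $\Sigma=\operatorname{supp}dN$ has no isolated points. This proves part 1.

If $t_2^2>4P$, formula (2) shows that only $b_{1,-}=(t_2-t_3)^2$ can vanish. For any fixed $\lambda\neq0$, each equation $b_{j,\varepsilon}=0$ with $j\ge2$ holds for at most countably many $\alpha$. This proves part 2.

If $t_2^2\ge4P$, then $w_{t_2,t_3}\ge0$ and $t_2+\varepsilon t_3\geq 0$. So $\widetilde\Delta_{e,\varepsilon}$ also has nonnegative imaginary part in the upper half-plane, and $0\le\tilde\xi_{e,\varepsilon}\le1$. Thus $s_G=-1$ in class $(0,+)$ and $s_G=1$ in the other classes. Comparing (4) and (7) at infinity gives
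$$\sum_{j\ge2\text{ even}}|G_{j,\pm}|=\pm E_\pm-2t_1,\qquad \sum_{j\text{ odd}}|G_{j,\pm}|=2(t_2\pm t_3).$$
Subtracting all four sums from $E_+-E_-$ gives $|\Sigma|=4(t_1-t_2)$. ∎

**Proof of Theorem 3.** Put $t_1=\tau_1\tau_2$, $t_2=\tau_1\tau_3$, $t_3=\tau_2\tau_3$ and $P=0$. Let $v=2t_2\cos$ and $w=w_{t_1,t_3}$. Up to scaling, $J[v,w]$ is an extended Harper model. By Corollary 2, its height $h_{j,\varepsilon}$ vanishes exactly when $\tau_1=\tau_2$, $j$ is odd and $\varepsilon=-1$.

The operator $D_x^*D_x-(\tau_1^2+\tau_2^2+\tau_3^2)$ has diagonal entries $v(x+n\omega)$. Its $(n,n+1)$ entry has squared modulus $w(x+n\omega)$. After a shift of phase, it is therefore gauge equivalent to $J[v(\cdot+\omega/2),w]$. By reflection, it is also equivalent to $J[v(\cdot-\omega/2),w]$.

Call its heights $h^\sharp_{j,\varepsilon}$. Applying Proposition 7(2) to $(v,w)$ and to $(v(\cdot-\omega/2),w)$ gives
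$$h_{j+1,\varepsilon}\le h^\sharp_{j,\varepsilon}\le h_{j-1,\varepsilon}\qquad(j\ge1).$$
So $h^\sharp_{j,\varepsilon}=0$ exactly when $\tau_1=\tau_2$, $j$ is even and $\varepsilon=-1$.

Finally, $\nu$ is odd in $E$, and $\nu(E)=N^\sharp(E^2-\tau_1^2-\tau_2^2-\tau_3^2)$ for $E>0$. The label $\nu=m\alpha+k$ thus corresponds to $j=|m|$ and $\varepsilon=(-1)^{k+1}$. ∎

## 7. Proof of Theorem 4(2)

By duality we may assume $0<\lambda\le1$, so that $J=J[2\lambda\cos,1]$ is admissible. The symmetry $E\mapsto-E$ gives $h_{j,+}=h_{j,-}$, and Theorem 1 gives $h_j>0$. Since $w$ is constant, $J^\sharp$ is a phase shift of $J$. Proposition 7(2) therefore gives $h_{j+1}<h_j$.

For the lower bound, fix a large $j$ and put $\sigma=h_j$, $y=\sqrt\sigma$ and $n=2j-1$. Note that $\sigma\to0$ as $j\to\infty$. Let $R$ be the monic polynomial of degree $2n$ whose zeros are $E_\pm$ and the endpoints of the gaps $G_{i,\pm}$, $1\le i<j$. On the set $\Sigma_j=\{t\in\mathbb R:R(t)\le0\}$, monotonicity gives $L\le\sigma$.

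The gap labels are equidistributed, so the normalized zero distribution of $R$ tends to $dN$. Hence $\limsup\frac1{2n}\log|R(z_j)|\le L(z)$ whenever $z_j\to z$. The sets $\Sigma_j$ decrease to $\Sigma$, where $L=0$. So $|R|\le e^{o(j)}$ within distance $y+1/j$ of $\Sigma_j$. By Cauchy's estimate,
$$|R|+|R'|\le Q=e^{o(j)}\quad\text{within distance $y$ of }\Sigma_j .$$

Take the branch $\sqrt R\sim z^n$ on $\mathbb C\setminus\Sigma_j$. For $t\in\Sigma_j$ and $0<s\le y$, let $d\ge s$ be the distance from $t+is$ to the zeros of $R$. At that point $|R|\le Qd$ and $|R'/R|\le2n/d$, so $|(\sqrt R)'|\le n\sqrt{Q/s}$. Thus
$$|\sqrt R(t+iy)-\sqrt R(t+i0)|\le2n\sqrt{Qy}. \tag{8}$$

Let $g(x,z)=(z-J_x)^{-1}_{00}$. The moment $(J_x^l)_{00}$ is a trigonometric polynomial of degree $l$ with top coefficient $\lambda^l$. Hence
$$\Phi(z):=\sqrt{R(z)}\,\langle g(x,z)\cos nx\rangle=\lambda^n/z+O(z^{-2}).$$
Integrate $\Phi$ around the rectangles $[a,b]\times[-y,y]$ over the components $[a,b]$ of $\Sigma_j$. This is legitimate because, outside the rectangles, $\Phi$ has at most inverse square root singularities at the endpoints. On the vertical sides $|\Phi|\le\sqrt{Q/|\operatorname{Im}z|}$.

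On the horizontal sides we use (8), the bound $\int_I|g(x,t+iy)|\,dt\le C\log(1/y)$, and the fact that $\sqrt R(t+i0)$ is imaginary on $\Sigma_j$. This gives
$$\pi\lambda^n\le e^{o(j)}\sqrt y\log\tfrac1y+\int_{\Sigma_j}\sqrt{|R(t)|}\,\langle|\operatorname{Re}g(x,t+iy)|\rangle\,dt. \tag{9}$$

At $z=t+iy$, Kotani's identity [Si] for the two Weyl functions at site $0$ reads $2L=\langle\log(1+y/|\operatorname{Im}M_\pm|)\rangle$. Put $d_\pm=|\operatorname{Im}M_\pm|+y/2$. The inequality $\log(1+u)\ge u/(1+u/2)$ gives $\langle1/d_\pm\rangle\le2L/y$. Also $|g|\le(d_++d_-)^{-1}\le\frac14(d_+^{-1}+d_-^{-1})$ and $\langle|\operatorname{Im}g|\rangle=\partial_yL$. Therefore
$$\langle|g|-|\operatorname{Im}g|\rangle\le\frac{L(z)}y-\partial_yL(z)=\frac1y\Big(L(t)+\int\chi'(t-u)\,dN(u)\Big),$$
where $\chi(s)=\frac s2\log(1+y^2/s^2)$.

The function $|R|\mathbf 1_{\Sigma_j}$ is $Q$-Lipschitz, and $\int_{-8}^8|\chi|\le Cy^2\log(1/y)$. Integration by parts gives
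$$\int_{\Sigma_j}|R|\,\langle|g|-|\operatorname{Im}g|\rangle\,dt\le CQ\Big(\frac\sigma y+y\log\frac1y\Big).$$
Now use $(\operatorname{Re}g)^2\le2|g|(|g|-|\operatorname{Im}g|)$ and the Cauchy–Schwarz inequality in (9). Since $y=\sqrt\sigma$, we obtain
$$\lambda^{2j-1}\le e^{o(j)}h_j^{1/4}\log(1/h_j).$$
Taking logarithms yields $\liminf_j j^{-1}\log h_j\ge8\log\lambda$. ∎
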